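\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newcommand{\g}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\aff}{\mathfrak{aff}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}

\title{Smooth Linearization of Poisson Structures of Parabolic Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Weinstein's linearization problem for semidirect products of a reductive Lie algebra and a nilpotent one that it grades positively. Our main result is that, when the second polynomial Poisson cohomology is finite dimensional, smooth linearizability is equivalent to formal linearizability and is decided by a finite jet. The Levi factor can be non-compact and of any rank. In particular, the Lie algebra of affine transformations of $\R^n$ is smoothly non-degenerate for every $n$.
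\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many geometric structures have a first order approximation, or \emph{linearization}, around a submanifold. Pugliese, Sparano and Vitagliano \cite{PSV} construct one for differential operators of any order. They also show that the resulting \emph{fiber-wise linear} operators on a vector bundle become first order operators on the dual bundle. Once a linearization is available, the basic question is whether the original structure is isomorphic to it. Here we use the passage to the dual bundle to study the best known instance of this question in Poisson geometry.

Let $\pi$ be a Poisson structure vanishing at a point. Its linear part is the Lie--Poisson structure $\pi_\g$ on the dual of a Lie algebra $\g$. Weinstein \cite{W83} calls $\g$ formally (resp.~analytically, smoothly) \emph{non-degenerate} if every formal (resp.~analytic, smooth) such $\pi$ is locally isomorphic to $\pi_\g$. The formal obstructions lie in $H^2(\g,S^k\g)$, $k\geq 2$.

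Semisimple Lie algebras are formally and analytically non-degenerate \cite{W83,C84}, but the smooth problem is different. Compact semisimple Lie algebras are smoothly non-degenerate \cite{C85}, and so is $\mathfrak{sl}(2,\C)$ \cite{MZ}, whereas $\mathfrak{sl}(2,\R)$ and all semisimple Lie algebras of real rank at least two are not \cite{W83,W87}. Accordingly, the smooth Levi decomposition \cite{MoZ} is limited to compact Levi factors. Outside the reductive case, the smooth results known to us concern low dimensions and some solvable families, such as products of copies of $\aff(1)$ \cite{D,DM}. Dufour and Zung \cite{DZ} proved that $\aff(n)=\mathfrak{gl}(n)\ltimes\R^n$ is formally and analytically non-degenerate. As far as we know, the smooth case had remained open for general $n$.

We say that $\g=\fl\ltimes\fn$ is \emph{of parabolic type} if $\fl$ acts faithfully and completely reducibly on $\fn$, and some central element of $\fl$ acts on $\fn$ with positive eigenvalues. Our main result is the following (see Theorems \ref{thm:smooth} and \ref{thm:parabolic}).

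\begin{theorem}\label{thm:main}
Let $\g=\fl\ltimes\fn$ be a real Lie algebra of parabolic type with $\dim H^2(\g,S\g)<\infty$. There is an integer $N$ such that, for a smooth Poisson structure $\pi$ with linear part $\pi_\g$, the following conditions are equivalent:
\begin{enumerate}
\item $\pi$ is smoothly linearizable;
\item $\pi$ is formally linearizable;
\item $\pi$ and $\pi_\g$ have the same $N$-jet in suitable coordinates.
\end{enumerate}
If $H^2(\g,S^k\g)=0$ for all $k\geq 2$, then $\g$ is smoothly non-degenerate. The finiteness hypothesis is automatic unless some element of $\fl_\C$ acts on $\fn_\C$ as $\operatorname{diag}(1,-1,0,\ldots,0)$ in a suitable basis.
\end{theorem}

\begin{theorem}\label{thm:aff}
The real Lie algebras $\aff(n,\R)$ and $\aff(n,\C)$, and all their finite products, are smoothly non-degenerate.
\end{theorem}

Thus the nilradical removes the flat obstructions carried by a non-compact Levi factor. Theorem \ref{thm:main} applies to Lie algebras with any prescribed Levi factor, and to all proper parabolic subalgebras of $\math fr{sl}(n,\R)$ except one series and one isolated case. Its finiteness hypothesis cannot be dropped (Example \ref{ex:sharp}). It reduces the smooth problem to a finite algebraic one, which we solve only in the setting of Theorem \ref{thm:aff}.

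The analytic input is a Nash--Moser theorem of M\u arcu\c t and Zeiser \cite{MZ}. It gives linearization whenever the complex of flat multivector fields has suitable homotopy operators, and our work consists in constructing them. A contracting flow, used as in Sternberg \cite{S}, reduces the problem to a finite system of differential operators on $\fl^*$. This system need not be holonomic, but we show, on the dual space $\fl$, that it is holonomic in the relevant degrees. Hence a polynomial in the Euler operator is homotopic to zero there, and every such polynomial is invertible on flat functions. The idea of treating the Poisson complex as a complex of $D$-modules is due to Pym and Schedler \cite{PS}. It is applied in \cite{MPS} to holomorphic Poisson structures on Hilbert schemes, where $\aff(n)$ appears as a local model. Our use of the nilpotent cone goes back to Hotta and Kashiwara \cite{HK}.

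Here is the plan. Section \ref{sec:reduced} introduces the reduced Poisson complex. In Section \ref{sec:euler} we derive an algebraic homotopy from holonomicity, and in Section \ref{sec:flat} we turn it into a linearization theorem. Section \ref{sec:parabolic} contains the proof of holonomicity for Lie algebras of parabolic type. In Section \ref{sec:examples} we prove Theorem \ref{thm:aff} and discuss further examples.

\section{The Reduced Poisson Complex}\label{sec:reduced}

In this section we fix our notation and isolate a subcomplex of the Poisson complex that lives on $\fl^*$.

Let $\g$ be a finite dimensional real Lie algebra. We regard $u\in\g$ as a linear function on $\g^*$ and put $X_u=\{u,-\}$. Multivector fields on $\g^*$ are elements of $\wedge^\bullet\g^*\otimes C^\infty(\g^*)$. Up to sign, the Poisson differential is the Chevalley--Eilenberg differential $d$, and
\begin{equation}\label{eq:cartan}
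d\iota_u+\iota_u d=X_u+\ad^*_u .
\end{equation}
Multivector fields with homogeneous coefficients of degree $k$ form a subcomplex computing $H^\bullet(\g,S^k\g)$.

\begin{definition}
A \emph{grading element} is an element $\zeta\in\g$ such that $\ad\zeta$ is diagonalizable with non-negative real eigenvalues. We denote by $\fl$ the kernel of $\ad\zeta$ and by $\fn$ the sum of the other eigenspaces, so that $\g=\fl\ltimes\fn$. The Lie algebra $\g$ is \emph{of parabolic type} if it has a grading element for which $\fl$ acts faithfully and completely reducibly on $\fn$.
\end{definition}

Fix any grading element. Choose a basis $(e_i)$ of $\fl$ and an eigenbasis $(f_\alpha)$ of $\fn$, with eigenvalues $w_\alpha>0$. Let $(x_i,y_\alpha)$ be the corresponding coordinates on $\g^*$ and $(\theta^i,\theta^\alpha)$ the dual basis. The chain map
\[
\Theta:=d\iota_\zeta+\iota_\zeta d=\sum_\alpha w_\alpha y_\alpha\frac{\partial}{\partial y_\alpha}+\ad^*_\zeta
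\]
gives \emph{weight} $w_\alpha$ to $y_\alpha$, weight $-w_\alpha$ to $\theta^\alpha$, and weight zero to $x_i$ and $\theta^i$. Let $U^q$ be the weight zero part of $\wedge^q\fn^*\otimes S\fn$, and put $V=\wedge^\bullet\fl^*\otimes U$. Since the $w_\alpha$ are positive, $V$ is finite dimensional.

The multivector fields in $V\otimes C^\infty(\fl^*)$ form a subcomplex, which we call the \emph{reduced complex}. On it, $d$ is a matrix of differential operators with polynomial coefficients. From now on we complexify. Let $W$ be the Weyl algebra generated by the $x_i$ and the $\xi^i:=\partial/\partial x_i$, and put
\[
\cO=\C[\xi^1,\ldots,\xi^{\dim\fl}]=\C[\fl],\qquad \xi=\sum_i\xi^ie_i .
\]
So $W$ is also the algebra of polynomial differential operators on $\fl$. Denote by $Y_u\in W$ the Hamiltonian vector field of $u\in\fl$ on $\fl^*$, and put $Y_i=Y_{e_i}$. Then $d=d_\fl+d_\fn$, where $d_\fl$ is the Chevalley--Eilenberg differential of $\fl$, that is, $\sum_i\theta^iY_i$ plus a constant matrix, and
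\begin{equation}\label{eq:dn}
d_\fn=\kappa(\xi)+d_0,\qquad \kappa(\xi)=\sum_\alpha\theta^\alpha[f_\alpha,\xi].
\end{equation}
Here $[f_\alpha,\xi]\in\fn\otimes\cO$ acts by multiplication, and $d_0$ is the differential of $\fn$ with coefficients in $S\fn$. Notice that $d_\fn$ has entries in $\cO$.

For a polynomial map $a=\sum a^ie_i:\fl\to\fl$ we put $Y_a=\sum a^i(\xi)Y_i$. In the terminology of \cite{PSV}, $\cO$ consists of the core operators on $\fl^*$, and $Y_a$ is a sum of fiber-wise linear operators of higher order. We need the following special case of the correspondence in \cite{PSV}.

\begin{lemma}\label{lem:fwl}
Assume that $\fl$ is unimodular, and put $v(\xi)=[a(\xi),\xi]$. Then
\[
Y_a=\sum_k v^kx_k=\sum_k x_kv^k+\operatorname{div}v,\qquad [Y_a,P]=-dP(v)\quad(P\in\cO).
\]
\end{lemma}

\begin{proof}
Use $Y_i=\sum c_{ij}^kx_k\xi^j$, $[x_k,P]=-\partial P/\partial\xi^k$ and $\sum_jc_{ij}^j=0$.
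\end{proof}

\section{Holonomicity and the Euler Operator}\label{sec:euler}

We now encode the reduced complex in a complex of $W$-modules. For the basic facts on such modules we refer to \cite{HTT}. We filter $W$ by the degree in $x$. Supports are then subsets of $\fl$, and characteristic varieties are subsets of $T^*\fl$. A finitely generated module is \emph{holonomic} if its characteristic variety has dimension at most $\dim\fl$. Such a module has a finite dimensional endomorphism algebra.

Let $K_p=W\otimes(V^p)^*$, regarded as a left module of row vectors. Right multiplication by the matrix $d$ makes $K_\bullet$ a complex of free modules, with differential $\partial:K_{p+1}\to K_p$. Every matrix in $\operatorname{End}V\otimes W$ acts on $K$ in the same way, and is determined by this action. In particular, this applies to the \emph{Euler operator}
\[
\cE=\sum_ix_i\frac{\partial}{\partial x_i}+\sum_\alpha y_\alpha\frac{\partial}{\partial y_\alpha},
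\]
which commutes with $d$.

\begin{definition}
The pair $(\g,\zeta)$ is \emph{$m$-holonomic} if $H_q(K)$ is holonomic for all $q\leq m$.
\end{definition}

\begin{proposition}\label{prop:b}
If $(\g,\zeta)$ is $m$-holonomic, there are a non-zero polynomial $b$ and a matrix $h\in\operatorname{End}V\otimes W$ of degree $-1$ such that
\begin{equation}\label{eq:b}
b(\cE)=dh+hd\qquad\text{in degrees }p\leq m .
\end{equation}
Moreover, $H^p(\g,S^k\g)=0$ whenever $p\leq m$ and $b(k)\neq0$.
\end{proposition}

\begin{proof}
By holonomicity, there is a polynomial $b_0\neq0$ such that $\phi=b_0(\cE)$ acts as zero on $H_q(K)$ for all $q\leq m$. We show by induction on $q\leq m+1$ that $\phi^q$ is homotopic to a chain map $\psi$ vanishing in degrees $<q$.

This is trivial for $q=0$. Given $\psi$ for some $q\leq m$, the submodule $\psi(K_q)$ consists of cycles, so $\phi\psi(K_q)$ consists of boundaries. As $K_q$ is free, there is a map $\sigma:K_q\to K_{q+1}$ with $\partial\sigma=\phi\psi$ on $K_q$. Extend $\sigma$ by zero. Then $\phi\psi-\partial\sigma-\sigma\partial$ is homotopic to $\phi^{q+1}$ and vanishes in degrees $\leq q$. This proves \eqref{eq:b} with $b=b_0^{m+1}$.

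For the last claim, a polynomial cocycle of non-zero weight is exact because $\Theta$ is homotopic to zero. A cocycle $A$ of weight zero and polynomial degree $k$ satisfies $b(k)A=d(hA)$ by \eqref{eq:b}.
\end{proof}

\section{Flat Multivector Fields and Smooth Linearization}\label{sec:flat}

In this section we pass from \eqref{eq:b} to a smooth linearization theorem. Write $z=(x,y)$, and let $B$ be the closed Euclidean unit ball in these coordinates. Let $\mathfrak X_0^p$ be the space of smooth $p$-vector fields on $B$ that are \emph{flat}, i.e.~vanish to infinite order at the origin. We use the following result.

\begin{theorem}[{M\u arcu\c t--Zeiser \cite[Theorem 4]{MZ}}]\label{thm:MZ}
Put $|A|_{j,k}=\big\||z|^{-k}A\big\|_{C^j(B)}$. Assume that there are linear maps $H:\mathfrak X_0^{p}\to\mathfrak X_0^{p-1}$, $p=2,3$, with $dH+Hd=1$ on $\mathfrak X^2_0$, and integers $c_1,c_2,c_3\geq0$ such that
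\[
|HA|_{j,k}\leq C_{j,k}\,|A|_{j+c_1,\;k+c_2j+c_3}\qquad\text{for all }j,k\geq0 .
\]
Then every Poisson structure $\pi$ on $B$ with $\pi-\pi_\g$ flat is isomorphic to $\pi_\g$ around the origin.
\end{theorem}

It is more convenient to work with the norms
\[
\|A\|_{j,k}=\max_{|\gamma|\leq j}\ \sup_{z\neq0}\ |z|^{-k}|\partial^\gamma A(z)| .
\]
We call a linear operator $T$ \emph{tame} if $\|TA\|_{j,k}\leq C_{j,k}\|A\|_{j+c,k+c}$ for some fixed $c$. The Leibniz rule gives $|A|_{j,k}\leq C\|A\|_{j,k+j}$ and $\|A\|_{j,k}\leq C|A|_{j,k+j}$. Hence tame operators satisfy the estimate in Theorem \ref{thm:MZ}, with $c_2=2$.

We use the same norms on $B_0=B\cap\{y=0\}$. Differential operators with polynomial coefficients are tame. So are the restriction to $B_0$ and, since $|x|\leq|z|$, the pull-back from $B_0$ to $B$. It follows that Taylor expansion in $y$ up to a fixed order is tame.

Let $\Pi A$ be the weight zero component of the Taylor series of $A$ in $y$. Then $\Pi$ is a tame chain projection of $\mathfrak X_0^\bullet$ onto the reduced complex with flat coefficients on $B_0$.

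\begin{lemma}\label{lem:theta}
The operator $\Theta$ is bijective on $\ker\Pi$, with tame inverse.
\end{lemma}

\begin{proof}
Let $w_0=\min w_\alpha$ and choose $\nu$ with $\nu w_0>\sum w_\alpha$. An element of $\ker\Pi$ splits into its Taylor polynomial in $y$ of degree $<\nu$ and a remainder vanishing to order $\nu$ along $y=0$. The operator $\Theta$ preserves this splitting. The polynomial part is a finite sum of components of non-zero weight, and we divide each one by its weight.

On the coefficient $r$ of a basis element of $\wedge^\bullet\g^*$ in the remainder, $\Theta$ acts as $X_\zeta-c$, with $0\leq c\leq\sum w_\alpha$. Put $\varphi_t(x,y)=(x,e^{-w_\alpha t}y_\alpha)$. Let $|\gamma|\leq j$, and suppose that $\partial^\gamma$ contains $i$ derivatives in $y$. The chain rule produces a factor of size at most $e^{-iw_0t}$. If $i<\nu$, Taylor's formula for $\partial^\gamma r$ produces a further factor $Ce^{-(\nu-i)w_0t}$. All the points involved have norm at most $|z|$, so
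\[
\|r\circ\varphi_t\|_{j,k}\leq C e^{-\nu w_0t}\|r\|_{j+\nu,k}\qquad(t\geq0).
\]
Hence $r\mapsto\int_0^\infty e^{ct}\,r\circ\varphi_t\,dt$ is a tame operator preserving the space of remainders. As $X_\zeta(r\circ\varphi_t)=(X_\zeta r)\circ\varphi_t=-\partial_t(r\circ\varphi_t)$, integration by parts shows that it is a two-sided inverse of $X_\zeta-c$.
\end{proof}

\begin{lemma}\label{lem:euler}
For every polynomial $b\neq0$, the operator $b(\cE)$ is bijective on the reduced complex with flat coefficients, with tame inverse.
\end{lemma}

\begin{proof}
After factoring $b$ and separating the degrees in $y$, it is enough to invert $\sum x_i\partial/\partial x_i-c$ on flat functions, for $c\in\C$. The inverse is
\[
r\longmapsto\int_0^1t^{-c-1}r(tx)\,dt .
\]
For an integer $\mu>|c|$, the $\|-\|_{j,k}$-norm of the integrand is at most $t^{\mu-|c|-1}\|r\|_{j,k+\mu}$, so this operator is tame.
\end{proof}

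\begin{theorem}\label{thm:smooth}
Let $\g$ be a real Lie algebra with a grading element $\zeta$ such that $(\g,\zeta)$ is $2$-holonomic. Choose $N\geq1$ with $H^2(\g,S^k\g)=0$ for all $k>N$. Then, for smooth Poisson structures with linear part $\pi_\g$, conditions (1)--(3) of Theorem \ref{thm:main} are equivalent.
\end{theorem}

\begin{proof}
Such an $N$ exists by Proposition \ref{prop:b}. With $b$ and $h$ as in \eqref{eq:b}, put
\[
H=\iota_\zeta\,\Theta^{-1}(1-\Pi)+h\,b(\cE)^{-1}\Pi .
\]
This operator is tame by Lemmas \ref{lem:theta} and \ref{lem:euler}. Both inverses commute with $d$, so, on bivectors, $dH+Hd=(1-\Pi)+\Pi=1$. Taking real parts, we obtain operators as in Theorem \ref{thm:MZ}.

The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are clear. Assume (3). The lowest order term of $\pi-\pi_\g$ is a cocycle of some degree $k>N$. It is exact, so a change of coordinates of the form $z+O(|z|^k)$ removes it. Iterating, and using Borel's lemma, we find smooth coordinates in which $\pi-\pi_\g$ is flat. After rescaling, which preserves the isomorphism class of the germ of $\pi_\g$ up to the same constant factor, we may assume that $\pi$ is defined on $B$. Explicitly, we replace $\pi$ with $t\,m_t^*\pi$, where $m_t(z)=tz$ and $t>0$ is small, and use $t\,m_t^*\pi_\g=\pi_\g$. Theorem \ref{thm:MZ} now gives (1).
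\end{proof}

\begin{remark}
The choice $\zeta=0$ is allowed. Thus Theorem \ref{thm:smooth} also applies to every real Lie algebra whose complexified linear Poisson structure is holonomic in the sense of \cite{PS}.
\end{remark}

\section{Holonomicity for Lie Algebras of Parabolic Type}\label{sec:parabolic}

Throughout this section $\g$ is of parabolic type, and all Lie algebras are complexified. Our aim is to identify $2$-holonomicity with the hypothesis of Theorem \ref{thm:main}.

The Lie algebra $\fl$ is reductive, and it acts completely reducibly on all tensors over $\g$. Let $L$ be the simply connected group integrating $[\fl,\fl]$. For $\xi\in\fl$, denote by $\rk\xi$ the rank and by $\delta(\xi)$ the trace of $\ad\xi$ on $\fn$. For a semisimple $s\in\fl$, denote by $\fl_s$ and $\fn_s$ its centralizers, so that $\fn=\fn_s\oplus[s,\fn]$. We call $s$ a \emph{bireflection} if $\rk s=2$ and $\delta(s)=0$. The expression ``near $\xi$'' refers to the Zariski topology of $\fl$.

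\begin{theorem}\label{thm:parabolic}
The pair $(\g,\zeta)$ is $2$-holonomic if and only if $\dim H^2(\g,S\g)<\infty$. These conditions hold if $\fl$ contains no bireflection.
\end{theorem}

We begin by separating the two summands of $d$. Let $G_\bullet=\cO\otimes U^*$, with the transpose of $d_\fn$ as differential, and put $F_q=H_q(G)$. This is a complex of finitely generated graded $\cO$-modules, with a compatible and completely reducible action of $\fl$. Under the pairing $\langle P,f\rangle=(P(\partial/\partial x)f)(0)$, it is the graded dual of the weight zero part of the Chevalley--Eilenberg complex of $\fn$ with coefficients in $S\g$. Therefore the Hochschild--Serre theorem \cite{HS} gives
\begin{equation}\label{eq:HS}
H^\bullet(\g,S\g)\cong H^\bullet(\fl)\otimes H^\bullet(\fn,S\g)^\fl,\qquad H^q(\fn,S\g)^\fl\cong(F_q^{\,\fl})^\vee,
\end{equation}
where $\vee$ denotes the graded dual.

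On the other hand, $K=\wedge^\bullet\fl\otimes W\otimes_\cO G$, and $W$ is free over $\cO$. Filtering by the degree in $\wedge^\bullet\fl$, we get a spectral sequence
\begin{equation}\label{eq:ss}
E^1_{p,q}=\wedge^p\fl\otimes W\otimes_\cO F_q\ \Longrightarrow\ H_{p+q}(K).
\end{equation}
Its term $E^2_{0,q}$ is $Q(F_q)$, where, for an $\fl$-equivariant $\cO$-module $F$, we denote by $Q(F)$ the quotient of $W\otimes_\cO F$ by the $W$-submodule generated by the elements
\begin{equation}\label{eq:Q}
Y_u\otimes f-1\otimes u\cdot f,\qquad u\in\fl,\ f\in F .
\end{equation}
The functor $Q$ is right exact.

\begin{lemma}\label{lem:nilcone}
If $H_q(K)$ vanishes near every non-zero semisimple element of $\fl$, then it is holonomic.
\end{lemma}

\begin{proof}
The support of $H_q(K)$ is closed and $L$-invariant. Every orbit closure contains the semisimple part of each of its points, so the support lies in the nilpotent cone of $[\fl,\fl]$.

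Filter $K$ by the degree in $x$ plus the degree in $\wedge^\bullet\fl$. The differential preserves this filtration. For $u\in\fl$, the right hand side of \eqref{eq:cartan} is $Y_u$ plus a constant matrix. Hence multiplication by the symbol $\langle x,[u,\xi]\rangle$ of $Y_u$ is homotopic to zero on $\operatorname{gr}K$. As $\operatorname{gr}H_q(K)$ is a subquotient of $H_q(\operatorname{gr}K)$, the characteristic variety lies in the union of the conormal bundles to the nilpotent orbits. There are finitely many such orbits \cite{K}, so this union has dimension $\dim\fl$.
\end{proof}

The next three lemmas give the required vanishing.

\begin{lemma}\label{lem:rank}
Let $\xi\in\fl$. Then $F_q$ and $H_q(K)$ vanish near $\xi$ for all $q<\rk\xi$. If $\xi=s$ is semisimple and $u\in\fl_s$ acts as zero on $\fn_s$, then the only eigenvalue of $u$ on the cohomology of $(U,d_\fn(s))$ is $-\delta(u)$.
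\end{lemma}

\begin{proof}
Give degree $q-j$ to $\wedge^q\fn^*\otimes S^j\fn$. In \eqref{eq:dn}, $\kappa(\xi)$ preserves this degree and $d_0$ raises it. So the cohomology of $(U,d_\fn(\xi))$ is a subquotient of that of $(U,\kappa(\xi))$, equivariantly for the centralizer of $\xi$.

The latter complex is a direct summand of the Koszul cochain complex of the linear forms $[f_\alpha,\xi]\in S\fn$. These forms span a space of dimension $\rk\xi$, so there is no cohomology in lower degrees. Dually, the fiber of $G$ at $\xi$ is exact in those degrees. By Nakayama's lemma, so is $G$ near $\xi$, and \eqref{eq:ss} gives the claim on $K$.

For $\xi=s$ semisimple, the Koszul cohomology is
\[
\wedge^{\mathrm{top}}[s,\fn]^*\otimes\wedge^\bullet\fn_s^*\otimes S\fn_s ,
\]
on which $u$ acts by $-\delta(u)$.
\end{proof}

\begin{lemma}\label{lem:trace}
Let $s$ be semisimple, and let $a:\fl\to\fl$ be an $L$-equivariant polynomial map. If $a(s)$ acts as zero on $\fn_s$ and $\delta(a(s))\neq0$, then $K$ is exact near $s$.
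\end{lemma}

\begin{proof}
Put $\iota_a=\sum a^i(\xi)\iota_{e_i}$, and let $\rho$ be the representation of $\fl$ on $U$. The matrix $d_\fn$ commutes with $\cO$, so \eqref{eq:cartan} gives
\[
d\iota_a+\iota_ad=Y_a+\rho(a)+\ad^*_a|_{\wedge\fl^*}+\sum_{i,j}\theta^j[Y_j,a^i]\,\iota_{e_i}.
\]
Equivariance implies $[a(\xi),\xi]=0$ and $da([e_j,\xi])=[e_j,a]$. By Lemma \ref{lem:fwl}, $Y_a=0$ and the last term equals $\sum_j\theta^j\iota_{[a,e_j]}$, which cancels the previous one. Thus the chain map $\rho(a(\xi))$ is homotopic to zero.

This map comes from an $\cO$-linear endomorphism of $G$. By Lemma \ref{lem:rank}, it is a quasi-isomorphism of the fiber of $G$ at $s$, hence of $G$ near $s$. By \eqref{eq:ss}, it is a quasi-isomorphism of $K$ near $s$. A complex with a null-homotopic quasi-isomorphism is exact.
\end{proof}

\begin{lemma}\label{lem:bireflection}
Let $s$ be a bireflection. If $\dim F_2^{\,\fl}<\infty$, then $H_2(K)$ vanishes near $s$.
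\end{lemma}

\begin{proof}
Near $s$ we have $F_0=F_1=0$, hence $H_2(K)=Q(F_2)$. Let $I\subset\cO$ be the ideal of the variety $Z=\{\xi:\rk\xi\leq2\}$. By Lemma \ref{lem:rank}, a power of $I$ annihilates $F_2$. As $Q$ is right exact, it suffices to prove that $Q(M)=0$ near $s$ for each $M=I^jF_2/I^{j+1}F_2$. Notice that $M$ is graded and equivariant, and that $\dim M^\fl<\infty$ by complete reducibility.

First we describe $Z$. The map $L\times_{L_s}\fl_s\to\fl$ is a local biholomorphism at $s$. An element of $\fl_s$ close to $s$ is invertible on the plane $[s,\fn]$, so it lies in $Z$ if and only if it belongs to
\[
\mathfrak k=\{u\in\fl_s:[u,\fn_s]=0\}.
\]
The ideal $\mathfrak k$ acts faithfully on $[s,\fn]$, where it commutes with the two distinct eigenprojections of $s$. So it is abelian, hence central in the reductive Lie algebra $\fl_s$. It follows that $Z$ is smooth near $s$, and that the centralizers $\fl_\xi$ form a vector bundle on $Z$ near $s$. Moreover, $\fl_\xi$ is reductive and $\fl/T_\xi Z$ is the quotient of $\fl_\xi$ by a central ideal.

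Next we claim that the fiber $M_s$ has no non-zero $\fl_s$-invariant vector. Otherwise, by homogeneity, there is one in $M_{cs}$ for each $c\neq0$. The stabilizer $L_s$ is connected, so this vector extends to an $\fl$-invariant section of the restriction of $M$ to the closed orbit $L\cdot cs$. Infinitely many of these orbits are distinct. The restriction of $M$ to any finite union of them is surjective, and remains so on invariants. This contradicts $\dim M^\fl<\infty$. By complete reducibility, we conclude that $\fl_s\cdot M_s=M_s$.

Now extend any $u\in\fl_s$ to a polynomial map $a$ with $a(s)=u$ and such that $v(\xi)=[a(\xi),\xi]$ vanishes on $Z$ near $s$. At such a point $\xi\in Z$, the differential of $v$ annihilates $T_\xi Z$. Since $[\fl,\xi]\subset T_\xi Z$, it induces $\ad a(\xi)$ on $\fl/T_\xi Z$, and this endomorphism is traceless. Hence $\operatorname{div}v$ also vanishes on $Z$ near $s$. Lemma \ref{lem:fwl} shows that $Y_a\in W\!\cdot I$ near $s$. Multiplying the relations \eqref{eq:Q} by the $a^i$, we get
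\[
1\otimes\sum_ia^i\,(e_i\cdot f)=Y_a\otimes f=0\quad\text{in }Q(M)\text{ near }s,\qquad f\in M .
\]
The element $\sum a^i(e_i\cdot f)$ has value $u\cdot f(s)$ at $s$. These values span $M_s$, so, by Nakayama's lemma, such elements generate $M$ near $s$. Therefore $Q(M)=0$ near $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:parabolic}]
If $(\g,\zeta)$ is $2$-holonomic, then $\dim H^2(\g,S\g)<\infty$ by Proposition \ref{prop:b}. Conversely, assume that this dimension is finite, or that there are no bireflections. By Lemma \ref{lem:nilcone}, it is enough to show that $H_q(K)$, $q\leq2$, vanishes near each semisimple $s\neq0$. Faithfulness gives $\rk s\geq1$.

If $\rk s\geq3$, apply Lemma \ref{lem:rank}. If $\delta(s)\neq0$, which includes the case $\rk s=1$, apply Lemma \ref{lem:trace} with $a(\xi)=\xi$. In the remaining case $s$ is a bireflection, so $H^2(\g,S\g)$ is finite dimensional by assumption. Then $\dim F_2^{\,\fl}<\infty$ by \eqref{eq:HS}, and Lemmas \ref{lem:rank} and \ref{lem:bireflection} apply.
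\end{proof}

Theorems \ref{thm:smooth} and \ref{thm:parabolic} together prove Theorem \ref{thm:main}. For the statement on non-degeneracy, take $N=1$.

\section{Affine Lie Algebras and Other Examples}\label{sec:examples}

We first compute the full polynomial Poisson cohomology of $\aff(n)$. The vanishing in degree two, and formal non-degeneracy, are known \cite{BMP,DZ}. The proof below is short, and covers the lower degrees that we need for products.

\begin{proposition}\label{prop:aff}
Let $\g=\mathfrak{gl}(n,\C)\ltimes\C^n$. Then $H^\bullet(\g,S^k\g)=0$ for all $k\geq1$.
\end{proposition}

\begin{proof}
Take for $\zeta$ the identity matrix. Given a semisimple matrix $s\neq0$, choose a polynomial $p$ with $p(0)=0$ and $p=1$ on the non-zero eigenvalues of $s$. The map $a(\xi)=p(\xi)$ is equivariant, $a(s)$ annihilates $\ker s$, and $\delta(a(s))=\rk s\neq0$. By Lemmas \ref{lem:trace} and \ref{lem:nilcone}, all the homology modules of $K$ are holonomic. So $H^\bullet(\g,S\g)$ is finite dimensional by Proposition \ref{prop:b}, and, by \eqref{eq:HS}, so is the homology of
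\[
0\longrightarrow G_n^{\,\fl}\longrightarrow\cdots\longrightarrow G_0^{\,\fl}\longrightarrow0 .
\]
By Kostant's theorem \cite{K}, this is a complex of finitely generated graded free modules over $\cO^\fl$, a polynomial ring in $n$ variables. A free complex of length $n$ over this ring whose homology has finite length is exact in positive degrees, by the acyclicity lemma \cite{PSz}. Finally, $U^0=\C$ and $U^1=\fn^*\otimes\fn$, so $F_0$ is the quotient of $\cO$ by the entries of the matrix $\xi$. Thus $F_0=\C$, in polynomial degree zero, and \eqref{eq:HS} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aff}]
A product $\g$ as in the statement is of parabolic type, and its complexification is a product of complex affine Lie algebras. By Proposition \ref{prop:aff} and the K\"unneth formula, $H^2(\g,S^k\g)=0$ for $k\geq1$. Now apply Theorem \ref{thm:main}.
\end{proof}

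\begin{example}[Arbitrary Levi factors]
Let $\mathfrak s$ be any real semisimple Lie algebra, and let $R$ be a sum of at least three copies of a faithful representation. Put $\g=(\R\oplus\mathfrak s)\ltimes R$, with $\R$ acting by scalars. Every non-zero element of $\fl_\C$ has rank at least three, so Theorem \ref{thm:main} applies.
\end{example}

\begin{example}[Parabolic subalgebras]
Let $\g\subset\mathfrak{sl}(n,\R)$ be a proper parabolic subalgebra. We claim that Theorem \ref{thm:main} applies unless the block sizes are $(1,n-2,1)$ or $(2,2)$. For the sizes $(1,n-1)$ and $(n-1,1)$ we have $\g\cong\aff(n-1,\R)$, and Proposition \ref{prop:aff} applies. In the other cases we look for bireflections.

Join two indices when they lie in different blocks. The resulting graph is $2$-edge-connected. The non-zero eigenvalues of a diagonal matrix $s$ on $\fn$ correspond to the edges joining different entries of $s$. So a bireflection has two distinct entries, and determines a partition of the vertices with exactly two edges across.

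If one part is a single vertex, that vertex lies in a block of size $n-2$. The two eigenvalues are then opposite only when this block is preceded and followed by a block of size one. Suppose that both parts have at least two vertices. If some vertex had no neighbor across, the opposite part would lie in a single block, and there would be at least four edges across. So every vertex has a neighbor across, which forces the sizes $(2,2)$.
\end{example}

\begin{example}[The finiteness hypothesis is needed]\label{ex:sharp}
On $\R^5$, with coordinates $(\tau,a,y_+,y_-,y_0)$, consider the bracket whose non-zero components are
\[
\{\tau,y_\pm\}=y_\pm,\quad\{\tau,y_0\}=y_0,\quad\{a,y_\pm\}=\pm y_\pm,\quad\{y_+,y_-\}=f(a)\,y_0^2 .
\]
It satisfies the Jacobi identity for every function $f$. For $f=0$ it is the linear Poisson structure of a Lie algebra $\R^2\ltimes\R^3$ of parabolic type, in which $a$ is a bireflection. Take $f(a)=e^{-1/a^2}$, so that the bracket is formally linear.

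The bivector has rank at most two exactly where
\[
y_+y_-=y_+y_0=y_-y_0=f(a)y_0^3=0 .
\]
For the linear structure, the points of rank exactly two form a $3$-dimensional manifold. For the deformed one, they include the $2$-dimensional components $\{a=y_\pm=0,\ y_0\neq0\}$, which accumulate at the origin. So the two germs are not isomorphic.
\end{example}

\end{document}
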